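\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]

\newcommand{\uu}{{\bf u}}
\newcommand{\mm}{{\bf m}}
\newcommand{\jj}{{\bf j}}
\newcommand{\vv}{{\bf v}}
\newcommand{\ww}{{\bf w}}
\newcommand{\St}{{\mathbb S}}
\newcommand{\Tt}{{\mathbb T}}
\newcommand{\Id}{{\mathbb I}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fC}{{\mathfrak C}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\Om}{\Omega}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\Dv}{div}
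\DeclareMathOperator{\tr}{tr}

\title[Compressible Shear-Thinning and Viscoplastic Flows]
{Global Existence of Weak Solutions to the Equations of Compressible Shear-Thinning and Viscoplastic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Compressible non-Newtonian fluids, Bingham fluids, shear thinning, global weak solutions, effective viscous flux, vacuum.}
\subjclass{35Q35, 76A05, 76N10.}

\begin{document}

\begin{abstract}
Compressible isentropic flows with a maximal monotone viscous stress of growth $r-1$ are studied in a bounded domain, for arbitrary data of finite energy, vacuum included. Global weak solutions are constructed in three dimensions for $r>\frac95$ and $\gamma>\max\{1,\frac{3(r-1)}{5r-9}\}$, and in two dimensions for $r>\frac32$ and $\gamma>\max\{1,\frac{r-1}{2r-3}\}$. This range reaches below Ladyzhenskaya's exponent. It contains the Bingham and Carreau fluids, as well as shear-thinning power-law and Herschel--Bulkley fluids. The proof combines a bound on the oscillations of the density, obtained from the effective viscous flux, with a pressure estimate and an energy comparison at almost every fixed time.
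\end{abstract}

\maketitle

\section{Introduction}

Polymer solutions, muds, and waxy oils do not obey Newton's law of viscosity. Their apparent viscosity falls as the shear rate grows, and some of them do not flow until the stress exceeds a threshold. When compressibility is retained, their isentropic motion is described by
\begin{equation}\label{sys}
\begin{cases}
\rho_t+\Dv(\rho\uu)=0,\\
(\rho\uu)_t+\Dv(\rho\uu\otimes\uu)+\nabla p(\rho)=\Dv\St,\\
\St\in\cS(D\uu).
\end{cases}
\end{equation}
Here $\rho$ is the density, $\uu\in\R^d$ is the velocity, $d=2,3$, and $D\uu$ is the symmetric part of $\nabla\uu$. The pressure is $p(\rho)=a\rho^\gamma$ with $a>0$ and $\gamma>1$. The constitutive law $\cS$ is a maximal monotone map on the symmetric matrices, possibly multivalued, with nonempty values. We say that $\cS$ has \emph{exponent} $r>1$ if, for some $c_0,c_1>0$,
\begin{equation}\label{growth}
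|S|\le c_1(1+|D|^{r-1}),\qquad S:D\ge c_0|D^\circ|^r-c_1\qquad\text{for all } S\in\cS(D),
\end{equation}
where $D^\circ$ is the traceless part of $D$. The basic examples are the subdifferentials of
$$\tau_*|D^\circ|+\frac{\mu}{r}|D^\circ|^r+\frac{\mu_b}{r}|\tr D|^r,\qquad \mu>0,\quad \tau_*,\mu_b\ge0.$$
For $\tau_*=0$ this is the power law, which is shear-thinning if $r<2$. For $\tau_*>0$ it is the Herschel--Bulkley law, and the case $r=2$ is the Bingham law. The Carreau law with a positive viscosity at infinite shear also has exponent $2$.

We study \eqref{sys} in a bounded domain $\Om\subset\R^d$ under the conditions
\begin{equation}\label{data}
\begin{cases}
\rho(0)=\rho_0\in L^\gamma(\Om),\quad \rho_0\ge0,\\
(\rho\uu)(0)=\mm_0,\quad \mm_0=0\text{ where }\rho_0=0,\quad |\mm_0|^2/\rho_0\in L^1(\Om),\\
\uu|_{\partial\Om}=0.
\end{cases}
\end{equation}
For incompressible fluids the existence theory is well developed. Monotonicity gives weak solutions for $r\ge\frac{3d+2}{d+2}$, where the velocity is an admissible test function (Ladyzhenskaya \cite{La}). Other methods were needed to reach $r>\frac{3d}{d+2}$ in \cite{MNRR} and $r>\frac{2d}{d+2}$ in \cite{DRW}.

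Much less is known for \eqref{sys} in several dimensions. Mamontov \cite{M1,M2} treated a linear pressure and stresses of exponential growth, including a variant with a yield stress; see also \cite{Ba} for the linear pressure and \cite{ZP} for power laws. Feireisl, Liao and M\'alek \cite{FLM} used a singular bulk viscosity which keeps $\Dv\uu$ bounded. A model without inertia is solved in \cite{PS}. Burtea and Szlenk \cite{BS} solved the steady problem for $r>\frac{3d}{d+2}$ and large $\gamma$. For the evolution problem, Abbatiello, Feireisl and Novotn\'y \cite{AFN} constructed dissipative solutions, which satisfy the equations up to a defect measure. The existence of weak solutions is left open there, and again in the recent paper \cite{AF}.

For a Newtonian stress, weak solutions were obtained by Lions \cite{L2} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Hu and Wang \cite{HW} carried this method over to magnetohydrodynamics, and their argument is our starting point. They test the momentum equation with an inverse divergence of a slowly growing function of the density. A logarithm gives the equi-integrability of the pressure. A bounded cut-off then shows, through the effective viscous flux, that the oscillations of the density are more integrable than the density itself. The goal of the present paper is to use this idea to solve \eqref{sys}--\eqref{data} whenever
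\begin{equation}\label{range}
\gamma>1,\qquad \frac1r-\frac1d<\frac1{2\gamma' r'},
\end{equation}
where a prime denotes the conjugate exponent. For large $\gamma$ this allows every $r>\frac{3d}{d+2}$.

Our main concern is the case $r\le\frac{3d+2}{d+2}$, which includes the Bingham and shear-thinning laws. There neither $p$ nor $\rho\uu\otimes\uu$ is known to belong to $L^{r'}$ in space-time, so the limit equation cannot be tested with $\uu$. Moreover, nothing controls the oscillations of $\uu$ in time inside a vacuum. We proceed in three steps. First, although the effective viscous flux has no sign for a nonlinear stress, it still shows that the \emph{oscillation} of the pressure belongs to $L^{r'}$. Second, we use bounded cut-offs of the density as in \cite{HW}, but one level at a time, and each on a time interval whose length is fixed by the measure of the level set. This proves that the pressure itself belongs to $L^{r'}(\Om)$ at almost every time. Third, at such a time we compare the flow with a Lipschitz truncation of its own instantaneous velocity. This replaces the forbidden test function, and it works in the vacuum as well.

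The second and third steps are the new part of the proof. A bound of the type in the first step is used in \cite{AF} to renormalize dissipative solutions. The idea of comparing energy balances to obtain compactness of the density, and the use of the power $1/\gamma$ of the pressure defect, are due to Bresch and Burtea \cite{BB}, who treated the anisotropic Stokes system. We also use the relative energy of \cite{FJN}.

The paper is arranged as follows. Section 2 contains the definition of weak solutions, the main result, and the approximation scheme. Section 3 collects the tools, and Section 4 solves the approximate system. The compactness argument occupies Section 5, and Section 6 completes the proof.

\section{Main Results}

Let $Q=(0,T)\times\Om$, and write
$$\mm=\rho\uu,\qquad K=\tfrac12\rho|\uu|^2,\qquad P(z)=z\int_0^z\frac{p(y)}{y^2}\,dy .$$
For a smooth solution, the product of the momentum equation with $\uu$ gives
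$$\frac{d}{dt}E(t)+\int_\Om\St:D\uu\,dx=0,\qquad E(t)=\int_\Om\big(K+P(\rho)\big)\,dx.$$
By \eqref{growth} and Korn's inequality, this bounds $K$ and $\rho^\gamma$ in $L^\infty(0,T;L^1)$, $\uu$ in $L^r(0,T;W^{1,r}_0)$, and $\St$ in $L^{r'}(Q)$.

Scalar balance laws are always understood up to the boundary and the initial time. Thus ``$z_t+\Dv\ww\le F$, $z(0)=z_0$'' means
$$-\int_Q(z\chi_t+\ww\cdot\nabla\chi)\le\int_QF\chi+\int_\Om z_0\chi(0)\quad\text{for all }0\le\chi\in C^1_c([0,T)\times\ov\Om),$$
and similarly for equalities. A function $b\in C^1[0,\infty)$ is called \emph{admissible} if $b'$ is constant near infinity. A triple $(\rho,\uu,\St)$ is a \emph{finite energy weak solution} of \eqref{sys}--\eqref{data} if the following hold.

\begin{itemize}
\item We have $\rho\ge0$, $\uu\in L^r(0,T;W^{1,r}_0(\Om))$, $K\in L^\infty(0,T;L^1(\Om))$, and $p(\rho)\in L^q(Q)$ for some $q>1$. Moreover
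$$\rho\in C([0,T];L^\gamma_{weak}),\quad \mm\in C([0,T];L^{2\gamma/(\gamma+1)}_{weak}),\quad (\rho,\mm)(0)=(\rho_0,\mm_0).$$
\item The momentum equation holds in $\mathcal D'(Q)$, and $\St\in\cS(D\uu)$ almost everywhere in $Q$, including the set $\{\rho=0\}$.
\item For every admissible $b$,
\begin{equation}\label{ren}
b(\rho)_t+\Dv(b(\rho)\uu)=\big(b(\rho)-\rho b'(\rho)\big)\Dv\uu,\qquad b(\rho)(0)=b(\rho_0).
\end{equation}
\item With $E_0=\int_\Om(\frac{|\mm_0|^2}{2\rho_0}+P(\rho_0))\,dx$, for all $0\le\psi\in C^1_c[0,T)$,
\begin{equation}\label{energy}
-\int_0^T\psi'E\,dt+\int_Q\psi\,\St:D\uu\le\psi(0)E_0 .
\end{equation}
\end{itemize}

\begin{Theorem}\label{main}
Let $\Om\subset\R^d$, $d=2,3$, be a bounded domain of class $C^3$. Let $\cS$ be a maximal monotone law of exponent $r$, and assume \eqref{range}; that is,
\begin{align*}
r>\frac95,\quad&\gamma>\max\Big\{1,\frac{3(r-1)}{5r-9}\Big\}&&\text{if } d=3,\\
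r>\frac32,\quad&\gamma>\max\Big\{1,\frac{r-1}{2r-3}\Big\}&&\text{if } d=2.
\end{align*}
Then for all data \eqref{data} and every $T>0$, system \eqref{sys} has a finite energy weak solution in $Q$. In addition, $p(\rho(t))\in L^{r'}(\Om)$ for almost every $t$.
\end{Theorem}

\begin{Remark}
For Bingham and Carreau fluids the theorem covers every $\gamma>1$ in the plane and $\gamma>3$ in space. For $\gamma=7$, the usual Tait exponent of a liquid, it covers $r>\frac{15}8$ in space. We do not reach the whole range $\frac1r-\frac1d<\frac1{2\gamma'}$ in which the energy controls the convective term. In particular, the case $d=3$, $r=2$, $\frac32<\gamma\le3$ is not settled here.
\end{Remark}

\begin{Remark}
No parameter in the construction depends on $T$, so diagonal subsequences give a solution on $(0,\infty)$. For the law $\mu_0(\mu_1+|D^\circ|^2)^{(r-2)/2}D^\circ$, it is proved in \cite[Theorem 1.4]{AF} that global weak solutions, if they exist, converge exponentially to equilibrium. When $r\le2$, the conditions imposed there on $r$ and $\gamma$ follow from \eqref{range}.
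\end{Remark}

For $R\ge r$ and $\alpha,\delta\ge0$ put
$$\cS_\delta(D)=\cS(D)+\delta|D|^{R-2}D,\qquad \pi(\rho)=a\rho^\gamma+\alpha\rho^{R-1}.$$
If $\delta>0$, then $\cS_\delta$ is a maximal monotone law of exponent $R$. We denote by $\Pi$ the potential associated with $\pi$ as $P$ is with $p$. Weak solutions with the pressure $\pi$ are defined as above. The solutions of Theorem \ref{main} will be obtained from
\begin{equation}\label{app}
\begin{cases}
\rho_t+\Dv\jj=0,\qquad \jj=\rho\uu-\eps\nabla\rho,\\
(\rho\uu)_t+\Dv(\uu\otimes\jj)+\nabla\pi(\rho)=\Dv\Tt,\qquad \Tt\in\cS_\delta(D\uu),
\end{cases}
\end{equation}
with the Neumann condition for $\rho$. Here $(\Dv(\uu\otimes\jj))_i=\Dv(u_i\jj)$. The artificial diffusion and pressure are those of \cite{FNP,HW}. The form of the convective term comes from Brenner's model \cite{FV}.

\section{Auxiliary Results}

We write $\|\cdot\|_q$ for the norm of $L^q(\Om)$. As in \cite{FNP}, $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, $T_1(z)=z$ for $z\le1$, and $T_1(z)=2$ for $z\ge3$. Note that $0\le zT_k'(z)\le T_k(z)\le\min\{z,2k\}$ for $z\ge0$.

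\subsection{Known tools}
In the following statements $1<q<\infty$.

\smallskip\noindent
(T1) \emph{Korn's inequality.} We have $\|\vv\|_{W^{1,q}}\le C\|(D\vv)^\circ\|_q$ for $\vv\in W^{1,q}_0(\Om)$. This follows from Mikhlin's theorem after extension by zero.

\smallskip\noindent
(T2) \emph{The Bogovskii operator} \cite[Theorem 10.11]{FN}. There is a linear operator $\cB$, bounded from $L^q(\Om)$ to $W^{1,q}_0(\Om)$ for every $q$, with $\cB1=0$ and $\Dv\cB f=f-|\Om|^{-1}\int_\Om f$. It extends so that $\|\cB\Dv\ww\|_q\le C\|\ww\|_q$, where $\Dv\ww$ is the functional $\chi\mapsto-\int_\Om\ww\cdot\nabla\chi$ on $W^{1,q'}(\Om)$.

\smallskip\noindent
(T3) \emph{Lipschitz truncation} (Acerbi and Fusco; see \cite[Theorem 2.3]{DMS}). For $\vv\in W^{1,r}_0(\Om)$ and $L>0$ there is $\vv_L\in W^{1,\infty}_0(\Om)$ with $\|\vv_L\|_{W^{1,\infty}}\le CL$, which equals $\vv$ outside $B_L=\{x\in\Om:\mathcal M\vv+\mathcal M\nabla\vv>L\}$. Here $\mathcal M$ is the maximal operator. By the maximal theorem,
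$$L^r|B_L|\le C\|\vv\|^r_{W^{1,r}},\qquad \|\vv_L\|_{W^{1,q}}\le C\|\vv\|_{W^{1,q}}\quad(q\le r).$$
Also $L^r|B_L|\to0$ and $\vv_L\to\vv$ in $W^{1,r}$ as $L\to\infty$.

\smallskip\noindent
(T4) \emph{Products.} Suppose that $z_n\to z$ in $C([0,T];L^q_{weak})$, that $v_n\rightharpoonup v$ in $L^r(0,T;W^{1,r})$, and that $W^{1,r}$ is compactly embedded in $L^{q'}$. Then $z_n\to z$ in $C([0,T];(W^{1,r})^*)$, and hence $z_nv_n\to zv$ in distributions.

\smallskip\noindent
(T5) \emph{Renormalization} (\cite{DL}, \cite[Lemma 2.3]{L1}). Let $z\in L^{r'}(Q)$ and $\uu\in L^r(0,T;W^{1,r}_0)$ be extended by zero, and let $z^\ell$ be a mollification in $x$. Then $\Dv(z^\ell\uu)-\Dv(z\uu)^\ell\to0$ in $L^1$. Consequently, if $z_t+\Dv(z\uu)\le F\in L^1(Q)$ and $z(0)=z_0$, then
$$f(z)_t+\Dv(f(z)\uu)\le(f(z)-zf'(z))\Dv\uu+f'(z)F,\qquad f(z)(0)=f(z_0),$$
for every nondecreasing Lipschitz $f\in C^1$. For equalities, $f$ need not be monotone.

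\smallskip\noindent
(T6) \emph{Young measures} \cite{Pe}. A sequence $U_n$ bounded in $L^1(Q)$ has a subsequence generating a Young measure. For continuous $F$, let $\ov F$ be the average of $F$ with respect to this measure. Then $F(U_n)\rightharpoonup\ov F$ in $L^1$ if $F(U_n)$ is equi-integrable. If $F$ is bounded below, then $\int\chi\ov F\le\liminf\int\chi F(U_n)$ for bounded $\chi\ge0$.

\smallskip\noindent
(T7) \emph{Minty's argument.} Consider a probability measure on the graph of $\cS$ with $\ov{|D|^r}<\infty$. Then $\fD=\ov{S:D}-\ov S:\ov D\ge0$, and $\fD=0$ implies $\ov S\in\cS(\ov D)$. Indeed, $2\fD$ is the double average of $(S-\tilde S):(D-\tilde D)$, and $(\ov S-S_0):(\ov D-D_0)\ge-\fD$ whenever $S_0\in\cS(D_0)$.

\subsection{The balance of kinetic energy}
The next identity will be applied only to approximate solutions. It needs no lower bound on the density.

\begin{Lemma}\label{kin}
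Let $R>3$, $\uu\in L^R(0,T;W^{1,R}_0)$, $\jj\in L^{R/(R-2)}(Q)$, and let $\Sigma\in L^{R'}(Q)$ be symmetric. Assume that $\rho$ and $\mm=\rho\uu$ belong to $C([0,T];L^1_{weak})$, that $K\in L^1(Q)$, and that
$$\rho_t+\Dv\jj=0,\qquad \mm_t+\Dv(\uu\otimes\jj)=\Dv\Sigma .$$
Then for every $\chi\in C^1(\ov\Om)$,
$$\frac d{dt}\int_\Om\chi K+\int_\Om\chi\,\Sigma:\nabla\uu=\int_\Om\big(\tfrac12|\uu|^2\jj-\Sigma\uu\big)\cdot\nabla\chi\quad\text{in }\mathcal D'(0,T).$$
\end{Lemma}

\begin{proof}
Let a tilde denote the value at time $t+h$. For a.e. $t$,
$$\tilde K-K=\tfrac12(\tilde\mm-\mm)\cdot(\tilde\uu+\uu)-\tfrac12(\tilde\rho-\rho)\,\tilde\uu\cdot\uu .$$
Use the two equations on $(t,t+h)$ with the fixed test functions $\chi(\tilde\uu+\uu)$ and $\chi\tilde\uu\cdot\uu$, which lie in $W^{1,R}_0\subset C(\ov\Om)$. If $[\cdot]_h$ is the mean over $(t,t+h)$, we obtain
$$\frac1h\int_\Om\chi(\tilde K-K)=\frac12\int_\Om[\uu\otimes\jj-\Sigma]_h:\nabla\big(\chi(\tilde\uu+\uu)\big)-\frac12\int_\Om[\jj]_h\cdot\nabla(\chi\tilde\uu\cdot\uu).$$
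As $h\to0$, the four factors on the right converge strongly, locally in time, in $L^{R'}$, $L^R$, $L^{R/(R-2)}$ and $L^{R/2}$. The limit is the stated identity.
\end{proof}

\subsection{A norm adapted to short time intervals}
On a finite measure space and for $0<h\le1$, define
$$\|f\|_{[h]}=\inf\big\{\|f_1\|_{L^{r'}}+h^{-1}\|f_2\|_{L^1}:\ f=f_1+f_2\big\}.$$
This norm is monotone with respect to $|f|$.

\begin{Lemma}\label{norm}
{\rm(a)} We have $\int|fw|\le\|f\|_{[h]}\max\{\|w\|_{L^r},h\|w\|_{L^\infty}\}$.

{\rm(b)} If $f\ge0$, $\|f\|_{[h]}\le N$ and $Nh^{1-r}\le k\le2Nh^{1-r}$, then
$$\|T_k(f)\|_{L^{r'}}+h^{-1}\int_{\{f>k\}}f\le CN .$$

{\rm(c)} Suppose that $\|F_h\|_{[h]}\le C$, $F_h\to F$ in $L^1$, $w_h\to w$ in $L^r$, and $h\|w_h\|_{L^\infty}\to0$ as $h\to0$. Then $F\in L^{r'}$ and $\int F_hw_h\to\int Fw$.
\end{Lemma}

\begin{proof}
Part (a) is H\"older's inequality. For (b), take a nearly optimal splitting with $f_1,f_2\ge0$. Then $T_k(f)\le f_1+\min\{f_2,2k\}$, and
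$$\min\{f_2,2k\}^{r'}\le Ck^{r'-1}f_2,\qquad f\one_{\{f>k\}}\le Ck^{1-r'}f_1^{r'}+2f_2 .$$
The claim follows because $k^{r'-1}$ is comparable to $N^{r'-1}/h$. In (c), the $L^{r'}$ parts of $F_h$ are bounded in $L^{r'}$ and tend to $F$ in $L^1$, hence weakly in $L^{r'}$. The $L^1$ parts contribute at most $Ch\|w_h\|_{L^\infty}$.
\end{proof}

\section{The Faedo-Galerkin Approximation}

We call the data \emph{smooth} if $\rho_0$ is the sum of a positive constant and a nonnegative function in $C^\infty_c(\Om)$, and $\mm_0=\rho_0\uu_0$ with $\uu_0\in C_c^\infty(\Om)$.

\begin{Proposition}\label{gal}
Let $R\ge\max\{5,r,\gamma+1\}$, $\alpha,\delta>0$ and $0<\eps<1$, and let the data be smooth. Then \eqref{app} has a distributional solution which attains the data and has the following properties.
\begin{itemize}
\item[(1)] The inequality \eqref{energy} holds with $\Pi$ and $\Tt$ in place of $P$ and $\St$.
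\item[(2)] The following norms are bounded independently of $\eps$:
\begin{gather*}
\|K+\Pi(\rho)\|_{L^\infty(0,T;L^1)\cap L^{R'}(Q)},\qquad\|\uu\|_{L^R(0,T;W^{1,R}_0)},\\
\|\sqrt\eps\,\nabla\rho\|_{L^2(Q)},\qquad \|\jj\|_{L^2(Q)} .
\end{gather*}
\item[(3)] If $b\in C^1[0,\infty)\cap C^2(0,\infty)$ is convex and $|b'(z)|\le C(1+z^{R-2})$, then
$$b(\rho)_t+\Dv\big(b(\rho)\uu-\eps\nabla b(\rho)\big)\le(b(\rho)-\rho b'(\rho))\Dv\uu,\qquad b(\rho)(0)=b(\rho_0),$$
and $\|\eps\nabla b(\rho)\|_{L^1(Q)}\le C_b\sqrt\eps$.
\end{itemize}
\end{Proposition}

\begin{proof}
\emph{Step 1.} Mollify a measurable selection of $\cS_\delta$ at scale $1/N$. The resulting smooth map $S^N$ satisfies, uniformly in $N$,
$$|S^N(D)|\le C(1+|D|^{R-1}),\qquad S^N(D):D\ge\tfrac\delta2|D|^R-C,$$
and, for $S_0\in\cS_\delta(D_0)$,
\begin{equation}\label{almost}
(S^N(D)-S_0):(D-D_0)\ge-\frac CN\big(1+|D|^{R-1}+|S_0|\big).
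\end{equation}
Choose increasing finite-dimensional spaces $X_N\subset C^\infty_c(\Om;\R^d)$ which contain $\uu_0$ and whose union is dense in $W^{1,R}_0$. For $\uu\in C([0,T];X_N)$, the Neumann problem for $\rho$ has a unique classical solution. It is bounded above and away from zero in terms of $\int_0^T\|\Dv\uu\|_\infty dt$, and it depends on $\uu$ in a locally Lipschitz way in $C([0,T];W^{1,2})$; see \cite[Lemma 2.2]{FNP}. As in \cite{FNP}, the contraction principle then solves the momentum equation, projected on $X_N$ and with the stress $S^N$, for a short time. The solution satisfies
\begin{gather}
\frac d{dt}\int_\Om K_N+\int_\Om S^N(D\uu_N):D\uu_N=\int_\Om\pi(\rho_N)\Dv\uu_N,\label{g1}\\
\frac d{dt}\int_\Om\Pi(\rho_N)+\eps\int_\Om\Pi''(\rho_N)|\nabla\rho_N|^2=-\int_\Om\pi(\rho_N)\Dv\uu_N,\label{g2}\\
\frac d{dt}\int_\Om\rho_N^2+2\eps\int_\Om|\nabla\rho_N|^2=-\int_\Om\rho_N^2\Dv\uu_N.\label{g3}
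\end{gather}
These identities extend the solution to $[0,T]$. Since $R\ge5$, they give all the bounds in (2) except the one in $L^{R'}(Q)$. They also bound $\mm_N$ and $\sqrt\eps\nabla\rho_N^{(R-1)/2}$ in $L^2(Q)$. All these bounds are uniform in $N$ and $\eps$.

\emph{Step 2.} Fix $\eps$ and let $N\to\infty$ along a subsequence. By interpolation, $\rho_N$ is bounded in $L^{5(R-1)/3}(Q)$. The Aubin--Lions lemma therefore gives $\rho_N\to\rho$ in $L^R(Q)$, so that $\pi(\rho_N)\to\pi(\rho)$ in $L^{R'}(Q)$. The limit solves the parabolic equation and belongs to $L^2(0,T;W^{1,2})$, with $\rho_t$ in the dual space. Hence it also satisfies \eqref{g3}. Comparing the two identities gives $\nabla\rho_N\to\nabla\rho$ in $L^2(Q)$.

The projected equation gives $\mm_N\to\mm$ in $C([0,T];L^{2\gamma/(\gamma+1)}_{weak})$. By (T4), $\uu_N\otimes\jj_N\rightharpoonup\uu\otimes\jj$ and $K_N\rightharpoonup K$. Thus the momentum equation holds with $\Tt$ equal to the weak limit of $S^N(D\uu_N)$. By \eqref{g1} and Lemma \ref{kin} with $\chi=1$,
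$$\int_Q\psi\,S^N(D\uu_N):D\uu_N\to\int_Q\psi\,\Tt:D\uu\qquad\text{for }\psi\in C^1_c(0,T).$$
By \eqref{almost} and maximality, the Young measure of $(D\uu_N,S^N(D\uu_N))$ is carried by the graph of $\cS_\delta$. So (T6) and (T7) give $\Tt\in\cS_\delta(D\uu)$.

Property (1) follows from \eqref{g1}, \eqref{g2} and (T6). The inequality in (3) holds for $\rho_N$ by the chain rule. Moreover,
$$|\nabla b(\rho_N)|\le C|\nabla\rho_N|+C\rho_N^{(R-1)/2}\big|\nabla\rho_N^{(R-1)/2}\big|.$$
This bounds $\nabla b(\rho_N)$ in some $L^q(Q)$, $q>1$, for fixed $\eps$, and it bounds $\sqrt\eps\,\nabla b(\rho_N)$ in $L^1(Q)$ uniformly. Thus (3) holds in the limit.

\emph{Step 3.} Test the momentum equation with $\psi\cB\rho$, where $0\le\psi\le1$, $\psi\in C^1_c(0,T)$ and $\int|\psi'|\le2$, and let $\psi\to1$. Here $\cB\rho$ is bounded because $R-1>d$, and $(\cB\rho)_t=-\cB\Dv\jj$. We find
$$\alpha\|\rho\|^R_{L^R(Q)}\le C+C\|\Tt-\uu\otimes\jj\|_{L^{R'}(Q)}\|\rho\|_{L^R(Q)}+C\|\mm\|_{L^2(Q)}\|\jj\|_{L^2(Q)}.$$
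Since $R/(R-2)\le2$, both $\uu\otimes\jj$ and $K=\frac12\mm\cdot\uu$ are bounded in $L^{R'}(Q)$. This completes the proof of (2).
\end{proof}

\section{The Convergence of the Approximate Solutions}

Throughout this section the exponents satisfy
\begin{equation}\label{exp}
r>\frac32,\qquad R\ge\max\{r,2\gamma'+1\},\qquad (R-1)r'<s<\infty,\qquad\frac1s\ge\frac1r-\frac1d .
\end{equation}
In particular $W^{1,r}\subset L^s$, $s>2\gamma'r'$, and $s>R>3$. We put
\begin{equation}\label{exp2}
\theta=1-\frac1{2\gamma'},\qquad \sigma=1-\theta-\frac1s>0,\qquad \eta=\theta+r\sigma-1=\frac{r-1}{2\gamma'}-\frac rs>0 .
\end{equation}
We treat two kinds of sequences $(\rho_n,\uu_n,\Tt_n)$ together.

\smallskip\noindent
\textbf{Case A} (vanishing diffusion). These are the solutions of Proposition \ref{gal} with $\eps_n\to0$, while $\alpha$, $\delta$ and the data are fixed. In this case we rename $\cS_\delta$, $\pi$, $\Pi$ as $\cS$, $p$, $P$, so that $r=R$. We also set $\pi_n=p$, $\Pi_n=P$ and $\delta_n=0$.

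\smallskip\noindent
\textbf{Case B} (vanishing artificial stress and pressure). Here $p=a\rho^\gamma$. The triples are finite energy weak solutions for the law $\cS_{\delta_n}$ and the pressure $\pi_n=p+\alpha_n\rho^{R-1}$, where $0<\delta_n\to0$ and $0\le\alpha_n\to0$. Their initial data converge to $(\rho_0,\mm_0)$ in $L^1$, and their initial energies converge to $E_0$.

\smallskip
In both cases $\Tt_n=\St_n+\delta_n|D\uu_n|^{R-2}D\uu_n$ with $\St_n\in\cS(D\uu_n)$.

\begin{Proposition}\label{comp}
In either case, a subsequence of $(\rho_n,\uu_n,\St_n)$ converges weakly to a finite energy weak solution for the law $\cS$, the pressure $p$, and the data $(\rho_0,\mm_0)$. Moreover, $p(\rho(t))\in L^{r'}(\Om)$ for a.e. $t$.
\end{Proposition}

The proof takes the rest of the section. Let $e_n=K_n+\Pi_n(\rho_n)$. The energy inequality and (T1) give
\begin{equation}\label{bounds}
\|e_n\|_{L^\infty(0,T;L^1)}+\int_Q\big(|\nabla\uu_n|^r+|\St_n|^{r'}+\delta_n|\nabla\uu_n|^R\big)\le C.
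\end{equation}
Hence $\Tt_n-\St_n\to0$ in $L^{R'}(Q)$. We also have $|\mm_n|\le Ce_n^\theta$.

\subsection{On the integrability of the energy}
Suppose that $\mm\in L^\infty(0,T;L^{1/\theta})$ and $\uu\in L^r(0,T;W^{1,r}_0)$ satisfy $\mm_t+\Dv(\mm\otimes\uu)+\nabla\pi=\Dv\Tt$, with $\pi,\Tt\in L^q(Q)$ for some $q>1$. Suppose also that $b\in L^\infty(Q)$ solves $b_t+\Dv(b\uu)=f\in L^r(Q)$. By (T2), $\cB b$ lies in $L^\infty(0,T;W^{1,c}_0)$ for all finite $c$, and its time derivative lies in $L^r(0,T;L^s)$. So $\psi\cB b$ is a legitimate test function for $\psi\in C^1_c(0,T)$. For any time-independent $\mm_*\in L^{1/\theta}(\Om)$ we obtain
\begin{equation}\label{bog}
\begin{split}
\int_Q\psi\pi b={}&\frac1{|\Om|}\int_0^T\psi\int_\Om\pi\int_\Om b+\int_Q\psi\,(\Tt-\mm\otimes\uu):\nabla\cB b\\
&+\int_Q\psi\,(\mm-\mm_*)\cdot\cB\Dv(b\uu)-\int_Q(\mm-\mm_*)\cdot\cB(\psi'b+\psi f).
\end{split}
\end{equation}
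The terms containing $\mm_*$ add up to the integral of a time derivative, which is zero.

\begin{Lemma}\label{integ}
The sequence $e_n$ is bounded in $L^{R'}(Q)$, and $e_n|\uu_n|$ is bounded in $L^q(Q)$ for some $q>1$.
\end{Lemma}

\begin{proof}
In Case A the first claim is part of Proposition \ref{gal}. Consider Case B, omit the index $n$, and set $g(t)=\|\uu(t)\|_{W^{1,r}}$. Let $1<q\le R'$ and $\frac1\ell=\frac1q-\frac1s$. Apply \eqref{bog} with $\mm_*=0$, $b=T_k((1+\pi)^{q-1})$, and $\psi\to1$ with $\int|\psi'|\le2$. Then
$$b^{q'}\le(1+\pi)b,\qquad |f|\le Cb|\Dv\uu|,\qquad \|b(t)\|_{2\gamma'}\le C,$$
the last bound because $2\gamma'(q-1)\le1$. So the first term on the right of \eqref{bog} and the term with $\psi'$ are bounded. Next, (T2) gives
$$\int_\Om\big(|\mm||\uu||\nabla\cB b|+|\mm||\cB\Dv(b\uu)|+|\mm||\cB f|\big)\le Cg\|\mm\|_\ell\|b\|_{q'} .$$
For the last term we used $W^{1,c}\subset L^{\ell'}$, where $\frac1c=\frac1{q'}+\frac1r<1$. Since $\Tt$ is bounded in $L^q(Q)$, we may absorb $\|b\|_{L^{q'}(Q)}$ and let $k\to\infty$. Together with $\|K\|_q\le Cg\|\mm\|_\ell$, this yields
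\begin{equation}\label{boot}
\|e\|_{L^q(Q)}\le C+C\big\|\,g\,\|e^\theta\|_\ell\big\|_{L^q(0,T)} .
\end{equation}

If $1/q'\le\sigma$, then $\ell\theta\le1$, and the right side is bounded because $q<r$. So $e$ is bounded in $L^{q_1}(Q)$ for some $q_1>1$. Now assume a bound in $L^{q_0}(Q)$, where $q_1\le q_0<R'$, and let $1/q'>\sigma$. Suppose that
\begin{equation}\label{step}
\frac\theta{q_0}\le\frac1q-\frac1s,\qquad \frac1r+\frac{1/q'-\sigma}{q_0-1}\le\frac1q .
\end{equation}
The first condition permits interpolation between $L^1$ and $L^{q_0}$, which gives $\|e^\theta\|_\ell\le C\|e\|_{q_0}^{q_0'(1/q'-\sigma)}$. The second condition then bounds the right side of \eqref{boot}. For $q=q_0$, the conditions \eqref{step} read $2\gamma'q_0\le s$ and $q_0-1\le r\sigma$. Both are strict on $[q_1,R']$, because $R'\le r'$ and $R'-1\le\frac1{2\gamma'}<r\sigma$. Thus the exponent can be raised by a fixed amount at each step, and $R'$ is reached in finitely many steps.

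Finally, in both cases choose $\tilde s$ with $(R-1)r'<\tilde s<s$. By interpolation, $e_n$ is bounded in $L^{\tilde s/(R-1)}(0,T;L^{\tilde s'})$. Since $\uu_n$ is bounded in $L^r(0,T;L^s)$, the second claim follows.
\end{proof}

\subsection{Passing to the limit}
Along a subsequence, $\uu_n\rightharpoonup\uu$ in $L^r(0,T;W^{1,r}_0)$, and
$$\rho_n\to\rho\ \text{ in }C([0,T];L^\gamma_{weak}),\qquad \mm_n\to\mm\ \text{ in }C([0,T];L^{1/\theta}_{weak}).$$
We may assume that $(\rho_n,\uu_n,\nabla\uu_n,\St_n)$ generates a Young measure $Y_{t,x}$. Its first three variables are denoted by $(\varrho,\vv,A)$, and averages by $\langle\cdot\rangle$ or by a bar. For instance,
$$\ov p=\langle p(\varrho)\rangle,\qquad \ov{p\Dv\uu}=\langle p(\varrho)\tr A\rangle .$$

By (T4), $\mm=\rho\uu$ and $\mm_n\otimes\uu_n\rightharpoonup\mm\otimes\uu$. Hence $\langle\varrho|\vv-\uu|^2\rangle=0$. For bounded Lipschitz $f$, (T4) now gives $\rho\langle f(\vv)\rangle=\langle\varrho f(\vv)\rangle=\rho f(\uu)$. Therefore, $Y_{t,x}$-almost surely,
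\begin{equation}\label{dich}
\vv=\uu\ \text{ where }\rho>0,\qquad \varrho=0\ \text{ where }\rho=0 .
\end{equation}
In particular $\langle F(\varrho)\vv\rangle=\ov F\uu$. In Case B, $\alpha_n\rho_n^{R-1}(1+|\uu_n|)$ tends to zero in measure, and hence in $L^1$ by Lemma \ref{integ}. So in both cases
\begin{equation}\label{lim}
\rho_t+\Dv\mm=0,\qquad \mm_t+\Dv(\mm\otimes\uu)+\nabla\ov p=\Dv\ov\St .
\end{equation}
In Case B we also have, for every admissible $b$,
\begin{equation}\label{limb}
\ov b_t+\Dv(\ov b\uu)=\ov{(b-\rho b')\Dv\uu},\qquad \ov b(0)=b(\rho_0).
\end{equation}
In Case A, \eqref{limb} holds with ``$\le$'' for convex admissible $b\in C^2(0,\infty)$.

For integers $k\ge1$ define
$$p_k=T_k(p),\qquad P_k(z)=z\int_0^z\frac{p_k(y)}{y^2}\,dy,\qquad H_k=P-P_k .$$
The function $P_k$ is admissible and $zP_k'-P_k=p_k$. Both $P_k$ and $H_k$ are convex, because $zP_k''=p_k'$ and $0\le p_k'\le p'$. Moreover,
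\begin{equation}\label{Hk}
0\le H_k\le Cp\,\one_{\{p>k\}},\qquad p\le C(H_k+p_k).
\end{equation}
The second bound holds because integration over $(z/2,z)$ alone gives $H_k(z)\ge p(z/2)-p_k(z)$.

The fields $J_n=\Tt_n\uu_n-\St_n\uu$ are bounded in $L^1(Q)$. Passing to a subsequence, let $J$ be their weak-$*$ limit as measures on $\ov Q$. We claim that for $0\le\chi\in C^1(\ov\Om)$, in $\mathcal D'(0,T)$,
\begin{equation}\label{loc}
\begin{split}
&\frac d{dt}\int_\Om\chi(K+\ov{H_k})+\int_\Om\chi\,\ov{\St:D\uu}\\
&\quad\le\int_\Om\chi\,\ov{p_k\Dv\uu}+\int_\Om\big((K+\ov{H_k}+\ov p)\uu-\ov\St\uu-J\big)\cdot\nabla\chi .
\end{split}
\end{equation}
In Case B, Lemma \ref{integ} gives $\pi_n(\rho_n)\in L^{R'}(Q)$. It also gives $\mm_n\in L^{R/(R-2)}(Q)$, since $\theta\le\frac{R-2}{R-1}$. As $\delta_n>0$, Lemma \ref{kin} applies to each member of the sequence. For the same reason, \eqref{ren} extends to $b=\Pi_n-P_k$, by truncating $\Pi_n$ and using dominated convergence. We add these two balances. In Case A we add Lemma \ref{kin} to Proposition \ref{gal}(3) with $b=H_k$; the fluxes containing $\eps_n$ tend to zero in $L^1$. In both cases \eqref{loc} then follows from Lemma \ref{integ}, \eqref{dich} and (T6), because $\Tt_n:D\uu_n\ge\St_n:D\uu_n\ge-c_1$.

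\subsection{The effective viscous flux and the amplitude of oscillations}

\begin{Lemma}\label{osc}
The function $\Theta=\langle|p(\varrho)-p(\rho)|^{r'}\rangle^{1/r'}$ belongs to $L^{r'}(Q)$.
\end{Lemma}

\begin{proof}
In Case A, $p(\rho_n)$ is bounded in $L^{r'}(Q)$, and there is nothing to prove. In Case B we follow the computation in \cite{FNP,HW}. Let $\cA=\nabla\Delta^{-1}$ and $\cR=\nabla\cA$ on $\R^d$. Take $b\in C^1_c[0,\infty)$, $\psi\in C_c^\infty(0,T)$, and $\phi\in C^\infty_c(\Om)$ with $0\le\phi\le1$. Put $b_n=b(\rho_n)\one_\Om$, and let $f_n$ be the right side of \eqref{ren}. The test function $\psi\phi\cA b_n$ gives
\begin{align*}
\int_Q\psi\big(\phi\pi_n-\cR:(\phi\Tt_n)\big)b_n={}&\int_Q\psi\,u_n^j\big(b_n\cR_{ij}(\phi m_n^i)-\phi m_n^i\cR_{ij}b_n\big)\\
&+\int_Q\psi\,(\Tt_n-\mm_n\otimes\uu_n-\pi_n\Id):(\cA b_n\otimes\nabla\phi)\\
&-\int_Q\phi\,\mm_n\cdot(\psi'\cA b_n+\psi\cA f_n).
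\end{align*}
By \eqref{lim} and \eqref{limb}, the limit quantities satisfy the same identity.

The last two integrals converge to their counterparts. Indeed, $\cA b_n$ converges uniformly in $Q$, and $\cA f_n$ converges weakly in $L^r(0,T;W^{1,r})$, so (T4) applies. For the first integral we use \cite[Lemma 3.4]{FNP}: the expression $v\cR_{ij}w-w\cR_{ij}v$ is weakly sequentially continuous from $L^{q_1}\times L^{q_2}$ to $L^q$ if $\frac1{q_1}+\frac1{q_2}=\frac1q<1$. Take $s'<q<1/\theta$. The commutator is then bounded in $L^q$ and converges weakly there for every $t$. So it converges strongly in $L^{r'}(0,T;W^{-1,r'})$, and the first integral converges as well.

The functions $\xi_n=\cR:(\phi\St_n)$ are bounded in $L^{r'}(Q)$ independently of $\phi$. Along a further subsequence, include them in the Young measure as a variable $\xi$. With $w=p(\varrho)-\ov p$, we have shown that
$$\phi\,\langle w\,b(\varrho)\rangle=\langle(\xi-\ov\xi)\,b(\varrho)\rangle\quad\text{a.e. in }Q.$$
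By separability and dominated convergence, at a.e. point this holds for all bounded continuous $b$ at once. Choose $b=\operatorname{sign}(w)\min\{|w|,M\}^{r'-1}$, use H\"older's inequality, and let $M\to\infty$. The result is
$$\phi^{r'}\langle|w|^{r'}\rangle\le2^{r'}\langle|\xi|^{r'}\rangle .$$
Integrating and letting $\phi\to1$, we get $\langle|w|^{r'}\rangle\in L^1(Q)$.

It remains to bound $\ov p-p(\rho)$, which is nonnegative. Where $\ov p>0$, put $\kappa=\langle w_-\rangle/\ov p\in[0,1]$. Since $z^{1/\gamma}\ge\min\{z,1\}$, we have $\rho\ge(\ov p/a)^{1/\gamma}(1-\kappa)$. Hence $\ov p-p(\rho)\le\gamma\kappa\ov p\le\gamma\langle|w|\rangle$.
\end{proof}

By this lemma and \eqref{bounds}, the two defects
$$\fC=\langle(p(\varrho)-\ov p)\tr A\rangle,\qquad \fD=\ov{\St:D\uu}-\ov\St:D\uu$$
belong to $L^1(Q)$. The graph of $\cS$ is closed, so $\fD\ge0$ by (T7).

\subsection{The renormalized solutions}

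\begin{Lemma}\label{renlim}
The limit $(\rho,\uu)$ satisfies \eqref{ren}.
\end{Lemma}

\begin{proof}
In Case A this is (T5). In Case B, by \eqref{lim} it suffices to consider $b$ with $b'=0$ on some interval $[M,\infty)$. Apply (T5) to the equation \eqref{limb} for $z_k=\langle T_k(\varrho)\rangle$. We get \eqref{ren} for $z_k$ in place of $\rho$, with the error
$$b'(z_k)\,\big\langle(T_k(\varrho)-\varrho T_k'(\varrho))\tr A\big\rangle .$$
Since $z_k\to\rho$ a.e., we only have to show that the error tends to zero in $L^1(Q)$. From $a|\varrho-\rho|^\gamma\le|p(\varrho)-p(\rho)|$ we get $\langle|\varrho-\rho|^{r'}\rangle^{1/r'}\le C(1+\Theta)$. As $0\le T_k-\varrho T_k'\le T_k\one_{\{\varrho>k\}}$, the error tends to zero a.e. On the set $\{z_k\le M\}$,
$$\langle T_k^{r'}\rangle^{1/r'}\le M+2\langle|T_k(\varrho)-T_k(\rho)|^{r'}\rangle^{1/r'}\le M+C(1+\Theta).$$
So the error is dominated by $C(1+\Theta)\langle|A|^r\rangle^{1/r}\in L^1(Q)$.
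\end{proof}

\subsection{The pressure at almost every time}
Let $\mu_t=dx\otimes Y_{t,x}$. We regard $p=p(\varrho)$ and $p_k=p_k(\varrho)$ as functions on this measure space. Averaging with respect to $Y_{t,x}$ does not increase the norm $\|\cdot\|_{[h]}$. Put
$$e=K+\ov P,\qquad G(t)=1+\|A\|_{L^r(\mu_t)}.$$
Then $G\in L^r(0,T)$, $\|\uu(t)\|_{W^{1,r}}\le CG$, and $\|\ov\St(t)\|_{r'}\le CG^{r-1}$. Since $a\rho^\gamma\le\ov p$,
\begin{equation}\label{young}
|\mm|\le Ce^\theta,\qquad \rho|\ww|^2\le C\big(\ov p+|\ww|^{2\gamma'}\big)\quad\text{for all }\ww\in\R^d .
\end{equation}

All truncation levels below are integers. So only countably many integrable functions of time, built from the limit quantities and taking values in separable Lebesgue spaces, will occur. We call $t_0\in(0,T)$ \emph{regular} if it is a Lebesgue point of all of them, if the relations known to hold a.e. in $Q$ hold a.e. on $\{t_0\}\times\Om$, and if $|J|(\{t_0\}\times\ov\Om)=0$. Almost every time is regular. Fix such a $t_0$, and let $I_h=(t_0,t_0+h)$ with $h<\min\{1,T-t_0\}$. From now on constants may depend on $t_0$, but not on $h$. In particular $\int_{I_h}G^r\le Ch$.

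For $\varphi\in W^{1,\infty}_0(\Om;\R^d)$ define
$$\cE=\tfrac12\rho|\uu-\varphi|^2+\ov{H_k}.$$
Combine \eqref{loc} with the equations \eqref{lim}, tested with $\frac12\chi|\varphi|^2$ and $\chi\varphi$. For regular $t>t_0$ this gives
\begin{equation}\label{rel}
\begin{split}
&\Big[\int_\Om\chi\cE\Big]_{t_0}^t+\int_{t_0}^t\!\int_\Om\chi\,\ov{\St:D\uu}+\int_{(t_0,t)\times\ov\Om}\nabla\chi\cdot dJ\\
&\quad\le\int_{t_0}^t\!\int_\Om\Big(\chi\,\ov{p_k\Dv\uu}+\big((K+\ov{H_k}+\ov p)\uu-\ov\St\uu\big)\cdot\nabla\chi\Big)\\
&\qquad+\int_{t_0}^t\!\int_\Om\Big((\ov\St-\mm\otimes\uu-\ov p\,\Id):\nabla(\chi\varphi)+\tfrac12\mm\cdot\nabla(\chi|\varphi|^2)\Big).
\end{split}
\end{equation}

We first show that the norm $\|\cdot\|_{[h]}$ cannot grow much during a time $h$. Let
$$N_h=1+\|p\|_{[h]},\quad\text{the norm being taken with respect to }\mu_{t_0}.$$

\begin{Lemma}\label{window}
In Case B, let $N\ge N_h$ and $k=\lceil Nh^{1-r}\rceil$. Then for $t=t_0$ and for a.e. $t\in I_h$,
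$$\|p_k\|_{L^{r'}(\mu_t)}+\|e(t)\|_{[h]}\le CN .$$
\end{Lemma}

\begin{proof}
The function $b=p_k^{r'}$ is admissible, and $|b-zb'|\le Cb\le Ck^{r'-1}p_k$. By \eqref{limb}, $y=\int_\Om\ov b$ satisfies $|y'|\le Ck^{r'-1}y^{1/r'}G$. Lemma \ref{norm}(b) gives $y(t_0)\le CN^{r'}$. Hence, on $I_h$,
$$y^{1/r}\le CN^{r'-1}+Ck^{r'-1}h\le CN^{r'-1},$$
which is the first bound.

Let $\varphi$ be the Lipschitz truncation of $\uu(t_0)$ at the level $1/h$. Then $\|\varphi\|_{W^{1,r}}+h\|\varphi\|_{W^{1,\infty}}\le C$, and $\varphi=\uu(t_0)$ outside a set $B$ with $|B|\le Ch^r$. Because $s>2\gamma'r'$, the functions $|\varphi|^{2\gamma'}$ and $|\uu(t_0)|^{2\gamma'}$ are bounded in $L^{r'}$. By \eqref{young}, \eqref{Hk} and Lemma \ref{norm}(a),(b),
\begin{equation}\label{init}
\int_\Om\cE(t_0)\le C\int_B\big(\ov p+|\uu-\varphi|^{2\gamma'}\big)(t_0)\,dx+C\int_{\{p>k\}}p\,d\mu_{t_0}\le ChN .
\end{equation}
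The same pointwise bounds give $e+\rho|\varphi|^2\le C(\cE+\ov{p_k}+|\varphi|^{2\gamma'})$. Therefore
\begin{equation}\label{eh}
\big\|e+\rho|\varphi|^2\big\|_{[h]}\le CN+\frac Ch\int_\Om\cE .
\end{equation}
Now take $\chi=1$ in \eqref{rel}. By Lemma \ref{norm}(a) and \eqref{eh},
$$\int_\Om\cE(t)\le ChN+C\int_{t_0}^t\Big(NG+G^{r-1}+\frac1h\int_\Om\cE\Big).$$
Gronwall's inequality gives $\int_\Om\cE\le ChN$ on $I_h$, and \eqref{eh} concludes the proof.
\end{proof}

\begin{Lemma}\label{press}
For a.e. $t_0$ we have $p\in L^{r'}(\mu_{t_0})$.
\end{Lemma}

\begin{proof}
Only Case B needs a proof. Here $h$ and $\lambda$ denote powers of $2$.

\emph{Step 1: a summable sequence.} Define $\zeta\in L^{r'}(Q)$ by $\int_\Om\zeta b=\int_\Om\ov\St:\nabla\cB b$ for all $b\in L^r(\Om)$. Put $F=|\zeta|+|p(\varrho)-\ov p|$. Let $F_t^*$ be the decreasing rearrangement of $F$ with respect to $\mu_t$, with $F_t^*=0$ for $t>T$, and set
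$$\omega_h=\frac1{h^2}\int_{t_0}^{t_0+h}\!\int_0^{h^r}F_t^*(z)\,dz\,dt .$$
The inequalities of Jensen and Hardy, together with Lemma \ref{osc}, give
$$\int_0^T\sum_{h\le1}\omega_h^{r'}\,dt_0\le\int_0^T\sum_{h\le1}h^r\Big(h^{-r}\int_0^{h^r}F_t^*\Big)^{r'}dt\le C\int_0^T\|F\|^{r'}_{L^{r'}(\mu_t)}dt<\infty .$$
We fix a regular $t_0$ at which $\sum_h\omega_h^{r'}<\infty$.

\emph{Step 2: the time interval of a level.} Choose $\beta\in C^1$ with $0\le\beta\le1$, $\beta=0$ on $[0,\frac12]$, and $\beta=1$ on $[1,\infty)$. For $\lambda\ge1$ let
$$b=\beta(p/\lambda)^r,\qquad y(t)=\int_\Om\ov b\,dx,$$
and let $f$ be the right side of \eqref{limb}. Since $|b-zb'|\le Cb^{1/r'}$,
\begin{equation}\label{fb}
\|f\|_r\le CG,\qquad \|f\|_1\le Cy^{1/r'}G .
\end{equation}
Thus $|y(t)^{1/r}-y(t_0)^{1/r}|\le C_0(t-t_0)$ for $t>t_0$, with $C_0$ independent of $\lambda$. If $y(t_0)=0$ for some $\lambda$, then $p$ is bounded $\mu_{t_0}$-a.e. and we are done. Otherwise define $h=h(\lambda)$ by
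$$2C_0h\le y(t_0)^{1/r}<4C_0h .$$
Since $y(t_0)\le C/\lambda$, we have $h<\min\{1,T-t_0\}$ for all $\lambda\ge\lambda_0$. On $I_h$ the function $y$ is comparable to $h^r$. Hence $\|\ov b\|_c\le Ch^{r/c}$ there for every $c\ge1$.

\emph{Step 3: the estimate of one level.} We claim that, for some $\eta_1>0$,
\begin{equation}\label{level}
\lambda h^r\le Ch\,\kappa_h,\qquad\text{where }\kappa_h=\omega_h+h^{\eta_1}N_h\text{ and }h=h(\lambda).
\end{equation}
Take $0\le\psi\in C^1_c(I_h)$ with $\int\psi=1$ and $\psi+h|\psi'|\le C/h$. Then
$$\lambda h^r\le C\int_Q\psi\,\ov{pb}=C\int_Q\psi\,\ov p\,\ov b+C\int_Q\psi\,\langle(p-\ov p)b\rangle .$$
We compute $\int_Q\psi\,\ov p\,\ov b$ from \eqref{bog}, applied to \eqref{lim} and \eqref{limb} with $\mm_*=\mm(t_0)$. There are four kinds of terms.

\smallskip\noindent
(1) The term with the mean value is at most $Ch^r$.

\smallskip\noindent
(2) The viscous term and the term with $p-\ov p$ are together at most
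$$\int\psi\int Fb\,d\mu_t\,dt\le\int\psi\int_0^{y(t)}F_t^*(z)\,dz\,dt\le Ch\,\omega_h .$$

\smallskip\noindent
(3) By Lemma \ref{window} and \eqref{young}, at a.e. time in $I_h$ we can write $|\mm|+|\mm_*|\le m_1+m_2$, where
$$\|m_1\|_{r'/\theta}\le CN_h,\qquad \|m_2\|_{1/\theta}\le Ch^\theta N_h .$$
Use H\"older's inequality and (T2), with $\uu\in L^s$ and $\ov b\in L^c$. For $m_1$ we have $\frac rc=r(1-\frac\theta{r'}-\frac1s)=1+\eta$. For $m_2$ we have $\frac rc=r\sigma=1+\eta-\theta$. Hence
$$\int_\Om\big(|\mm||\uu||\nabla\cB\ov b|+|\mm-\mm_*||\cB\Dv(\ov b\uu)|\big)\le CGN_hh^{1+\eta}.$$
These terms therefore contribute at most $CN_hh^{1+\eta}$.

\smallskip\noindent
(4) Up to its sign, the last term of \eqref{bog} is
$$\frac1h\int_{I_h}G(t)\int_\Om(\mm(t)-\mm(t_0))\cdot\ww\,dx\,dt,\qquad \ww=\frac hG\,\cB(\psi'\ov b+\psi f).$$
Fix $t\in I_h$. By \eqref{fb} and interpolation, $\|\ww\|_{W^{1,c}}\le Ch^{r/c-1}$ for $1<c\le r$. Fix $c\in(1,r)$, and fix $\tau\in(0,1)$ with $(1-\tau)(1+\eta)>1$. Let $\ww_L$ be the Lipschitz truncation of $\ww$ at the level $L=h^{\tau-1}$. Then
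$$\|\nabla\ww_L\|_r^r\le CL^{r-c}\|\ww\|^c_{W^{1,c}}\le Ch^{\tau(r-c)},\qquad h\|\nabla\ww_L\|_\infty\le Ch^\tau .$$
Test \eqref{lim} on $(t_0,t)$ with the fixed function $\ww_L$. Lemmas \ref{norm}(a) and \ref{window} give
$$\Big|\int_\Om(\mm(t)-\mm(t_0))\cdot\ww_L\Big|\le CN_hh^{1+\tau(1-c/r)} .$$
The difference $\ww-\ww_L$ is bounded in $L^s$ and vanishes outside a set $B$ with $|B|\le CL^{-r}$. By the same two lemmas, $\int_Be\le CN_h/L$ at the times $t$ and $t_0$. At both times, therefore,
$$\int_\Om|\mm||\ww-\ww_L|\le C\Big(\int_Be\Big)^\theta|B|^\sigma\le CN_hL^{-1-\eta}=CN_hh^{(1-\tau)(1+\eta)} .$$

\smallskip\noindent
The powers of $h$ in (1), (3) and (4) all exceed $1$. This proves \eqref{level}.

\emph{Step 4: summation.} Let $p^{(h)}$ be the sum of the functions $p\,\one_{\{\lambda<p\le2\lambda\}}$ over all $\lambda\ge\lambda_0$ with $h(\lambda)=h$. The $p^{(h)}$ have disjoint supports, and their sum is $p\,\one_{\{p>\lambda_0\}}$. For each such $\lambda$ we have $\mu_{t_0}\{p>\lambda\}\le Ch^r$ and $\lambda\le Ch^{1-r}\kappa_h$. Summing geometric series in $\lambda$, we find
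\begin{equation}\label{pieces}
\|p^{(h)}\|_{L^{r'}(\mu_{t_0})}\le C\kappa_h,\qquad \|p^{(h)}\|_{L^1(\mu_{t_0})}\le Ch\,\kappa_h .
\end{equation}
Consequently, for every $h_0\le1$,
\begin{equation}\label{iter}
N_{h_0}\le C+C\Big(\sum_{h_0\le h\le1}\kappa_h^{r'}\Big)^{1/r'}+\frac C{h_0}\sum_{h<h_0}h\,\kappa_h .
\end{equation}
We know that $N_h\le Ch^{-\nu}$ with $\nu=1$. Suppose that this holds for some $\nu\in[\eta_1,1]$. Then $\kappa_h\le Ch^{-\tilde\nu}$ with $\tilde\nu=\nu-\eta_1/2\in(0,1)$, and \eqref{iter} gives $N_h\le Ch^{-\tilde\nu}$. After finitely many steps we have $\nu<\eta_1$. Then $\sum_h\kappa_h^{r'}<\infty$, and the lemma follows from \eqref{pieces}.
\end{proof}

\subsection{The energy balance at almost every time}

\begin{Lemma}\label{slice}
For a.e. $t_0$ and all $0\le\chi\in C^1(\ov\Om)$,
\begin{equation}\label{DC}
\int_\Om\chi\,(\fD-\fC)(t_0)\,dx\le\limsup_{h\to0}\frac1h\int_{I_h\times\ov\Om}|\nabla\chi|\,d|J| .
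\end{equation}
\end{Lemma}

\begin{proof}
Take a regular $t_0$ at which $N=1+\|p\|_{L^{r'}(\mu_{t_0})}$ is finite, and let $k=\lceil Nh^{1-r}\rceil$. Let $[\cdot]_h$ denote the mean over $I_h$. Then
\begin{equation}\label{avg}
\big[\,\|p_k\|^{r'}_{L^{r'}(\mu_t)}+\|e(t)\|_{[h]}\big]_h\le C .
\end{equation}
In Case B this follows from Lemma \ref{window}. In Case A it holds because $t_0$ is a Lebesgue point of the integrable functions $\|p\|^{r'}_{L^{r'}(\mu_t)}$ and $\|e(t)\|_{r'}$.

Let $\varphi$ be the Lipschitz truncation of $\uu(t_0)$ at a level $L(h)\to\infty$. Since $L^r|B_L|\to0$, we can let $hL(h)$ tend to zero so slowly that
$$h\|\varphi\|_{W^{1,\infty}}\to0,\qquad |B_{L(h)}|=o(h^r),\qquad \varphi\to\uu(t_0)\ \text{ in }W^{1,r}.$$
The first inequality in \eqref{init} now gives
$$\int_\Om\cE(t_0)\le C|B_{L(h)}|^{1/r}+Ck^{1-r'}\int_{\{p>k\}}p^{r'}d\mu_{t_0}=o(h).$$
In \eqref{rel} take a regular time $t=t_0+h$, drop $\cE(t)\ge0$, divide by $h$, and let $h\to0$. Apart from the term with $J$, the terms which contain neither $k$ nor $\varphi$ converge to their values at $t_0$. We examine the others.

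For a fixed integer $M\le k$, we have $|p_k-p_M|\le 2p_k\one_{\{p>M\}}$. So \eqref{avg} gives
$$\limsup_{h\to0}\Big[\int|p_k-p_M||A|\,d\mu_t\Big]_h\le C\Big(\int_{\{p>M\}}|A|^r\,d\mu_{t_0}\Big)^{1/r},$$
and the right side tends to zero as $M\to\infty$. Hence
$$\Big[\int_\Om\chi\,\ov{p_k\Dv\uu}\Big]_h\to\int_\Om\chi\,\ov{p\Dv\uu}(t_0).$$
Similarly $\ov{H_k}|\uu|\le C\langle p\one_{\{p>M\}}\rangle|\uu|\in L^1(Q)$, so that $[\int_\Om\ov{H_k}|\uu|]_h\to0$.

For the last line of \eqref{rel} we apply Lemma \ref{norm}(c) to the two pairs
\begin{align*}
F_h&=[\ov\St-\mm\otimes\uu-\ov p\,\Id]_h,& w_h&=\nabla(\chi\varphi);\\
F_h&=\varphi\otimes[\mm]_h,& w_h&=\chi\nabla\varphi+\tfrac12\varphi\otimes\nabla\chi .
\end{align*}
In both, $\|F_h\|_{[h]}\le C$, by \eqref{avg} and the bound $|\mm||\varphi|\le C(e+|\varphi|^{2\gamma'})$. Both $F_h$ converge in $L^1$. For the second this holds because $[\mm]_h\to\mm(t_0)$ in $L^{1/\theta}$ and $\varphi\to\uu(t_0)$ in $L^{2\gamma'}$. So the limit of this line is obtained by setting $\varphi=\uu(t_0)$. It equals
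$$\int_\Om\Big(\chi\,\ov\St:D\uu-\chi\,\ov p\Dv\uu-\big((K+\ov p)\uu-\ov\St\uu\big)\cdot\nabla\chi\Big)(t_0)\,dx .$$
The flux terms cancel, and what remains is \eqref{DC}.
\end{proof}

The flux defect $J$ is present because $\uu_n$ may oscillate or concentrate in time inside the vacuum. We now show that it has no effect at points where the density is positive.

\begin{Lemma}\label{sign}
We have $\fC\ge0$ almost everywhere in $Q$.
\end{Lemma}

\begin{proof}
By \eqref{dich}, $\fC=0$ where $\rho=0$. We prove that $\fD\le\fC$ a.e. on $\{\rho>0\}$.

Put $z_n=\rho_n$ in Case A and $z_n=T_1(\rho_n)$ in Case B. Then $z_n\to z$ in $C([0,T];L^\gamma_{weak})$, and $z>0$ a.e. on $\{\rho>0\}$. Let $W\subset\Om$ be a cube of side $l$ on which the mean of $z_n(t)$ is at least $\beta>0$. For $q\in\{r,R\}$, Poincar\'e's inequality gives
\begin{equation}\label{poin}
\|\ww\|_{L^q(W)}\le C_\beta\,l\,\|\nabla\ww\|_{L^q(W)}+C_{\beta,W}\int_W\rho_n|\ww| .
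\end{equation}
To see this, compare the mean of $\ww$ with its mean for the weight $z_n$. In Case B one uses $z_n\le2$, and in Case A Morrey's inequality, since then $q>d$. We also have
\begin{equation}\label{small}
\int_\Om\rho_n|\uu_n-\uu|\,dx\to0\ \text{ in }L^r(0,T),\qquad \delta_n^{1/R}\int_\Om\rho_n|\uu_n|\,dx\to0\ \text{ in }L^\infty(0,T).
\end{equation}
Indeed, the first quantity tends to zero in $L^1(0,T)$ by \eqref{dich}, and it is dominated by $C(1+\|\uu(t)\|_s)$. The second claim follows from \eqref{bounds}.

Along a subsequence, let $\cG$ be the weak-$*$ limit of $1+|\nabla\uu|^r+|\nabla\uu_n|^r+\delta_n|\nabla\uu_n|^R$ as measures on $\ov Q$. For a.e. $t_0$, the measures $h^{-1}\cG(\ov{I_h}\times\cdot)$ converge weakly-$*$ to a finite measure $\cG_{t_0}$ on $\ov\Om$. This follows from the differentiation theorem in $t$, applied to a countable dense set of test functions. Fix such a $t_0$ for which \eqref{DC} also holds.

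Let $W_\ell$ be the closed cube of side $\ell$ centered at $x_0$. Almost every $x_0$ with $\rho(t_0,x_0)>0$ is a Lebesgue point of $z(t_0)$ and of $(\fD-\fC)(t_0)$, and satisfies
$$z(t_0,x_0)=2\beta>0,\qquad \cG_{t_0}(W_\ell)\le C\ell^d\quad\text{for small }\ell .$$
Given an integer $M$, divide $W_\ell$ into $M^d$ equal cubes. If $\ell$ is small, the mean of $z(t_0)$ on each of them exceeds $3\beta/2$. If next $h$ is small and $n$ is large, the mean of $z_n(t)$ on each of them exceeds $\beta$ for all $t\in I_h$. Now
$$|J_n|\le|\St_n||\uu_n-\uu|+\delta_n|\nabla\uu_n|^{R-1}|\uu_n| .$$
Apply \eqref{poin} on each small cube, to $\uu_n-\uu$ with $q=r$ and to $\uu_n$ with $q=R$. Letting $n\to\infty$ and using \eqref{small}, we obtain
$$|J|(I_h\times\operatorname{int}W_\ell)\le C_\beta\frac\ell M\,\cG(\ov{I_h}\times W_\ell).$$
In \eqref{DC} take $\chi(x)=\chi_0((x-x_0)/\ell)$, where $\chi_0\ge0$ is smooth, has integral one, and is supported inside the unit cube centered at the origin. We get
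$$\int_\Om\chi\,(\fD-\fC)(t_0)\le\frac CM\cG_{t_0}(W_\ell)\le\frac{C\ell^d}M,$$
with $C$ independent of $\ell$ and $M$. Divide by $\ell^d$, let $\ell\to0$, and then let $M\to\infty$.
\end{proof}

\subsection{Strong convergence of the density and identification of the stress}
Let $Z=\ov P-P(\rho)\ge0$. The pressure is a power or a sum of two powers, so $Z$ is comparable to $\ov p-p(\rho)$. By Lemma \ref{osc}, $Z\in L^{r'}(Q)$. Since $P_k$ and $H_k$ are convex, $Z_k=\ov{P_k}-P_k(\rho)$ satisfies $0\le Z_k\le Z$, and $Z_k\to Z$ a.e. By \eqref{limb} and Lemma \ref{renlim},
$$(Z_k)_t+\Dv(Z_k\uu)\le-\big\langle(p_k(\varrho)-p_k(\rho))\tr A\big\rangle,\qquad Z_k(0)=0 .$$
The right side is dominated by $C\Theta\langle|A|^r\rangle^{1/r}\in L^1(Q)$. As $k\to\infty$, it converges to $-\fC-(\ov p-p(\rho))\Dv\uu$. Lemma \ref{sign} therefore yields
\begin{equation}\label{Z}
Z_t+\Dv(Z\uu)\le-(\ov p-p(\rho))\Dv\uu,\qquad Z(0)=0 .
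\end{equation}

In Case B we have $\ov p-p(\rho)=(\gamma-1)Z$, and we argue as in \cite{BB}. Apply (T5) with $f(Z)=(Z+\lambda)^{1/\gamma}-\lambda^{1/\gamma}$, $\lambda>0$. Since $|f-\gamma Zf'|\le\lambda^{1/\gamma}$,
$$\int_\Om f(Z(t))\,dx\le\lambda^{1/\gamma}\int_Q|\Dv\uu|\quad\text{for a.e. }t .$$
Letting $\lambda\to0$, we get $Z=0$.

In Case A the right side of \eqref{Z} is at most $CZ|\Dv\uu|$, and $\rho\in L^{r'}(Q)$. For $0<\lambda<1$ take $f(Z)=\log\frac{\lambda+Z}{\lambda(1+Z)}$. This function is bounded and increasing, with $f(0)=0$ and $Zf'\le1$. By (T5),
$$f(Z)_t+\Dv(f(Z)\uu)\le f(Z)\Dv\uu+C|\Dv\uu| .$$
Test this with the mollification $\rho^\ell$. By (T5), $\rho^\ell_t+\Dv(\rho^\ell\uu)\to0$ in $L^1$, and so
$$\int_\Om\rho f(Z)(t)\,dx\le C\int_Q\rho|\Dv\uu|\quad\text{for a.e. }t,$$
with $C$ independent of $\lambda$. Letting $\lambda\to0$ shows that $Z=0$ on $\{\rho>0\}$. On $\{\rho=0\}$ it vanishes by \eqref{dich}.

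Thus $Z=0$ in both cases. As $P$ is strictly convex, $\varrho=\rho$ almost surely. Hence $\rho_n\to\rho$ in $L^1(Q)$, $\ov p=p(\rho)$, and $\fC=0$. Now \eqref{DC} with $\chi=1$ gives $\int_\Om\fD(t_0)\,dx\le0$ for a.e. $t_0$. So $\fD=0$, and (T7) yields
$$\ov\St\in\cS(D\uu)\quad\text{a.e. in }Q,$$
the vacuum included.

The equations are \eqref{lim} and Lemma \ref{renlim}. The energy inequality passes to the limit by Lemma \ref{integ} and (T6). Lemma \ref{integ} gives $p(\rho)\in L^{R'}(Q)$, and Lemma \ref{press} gives $p(\rho(t))\in L^{r'}(\Om)$ for a.e. $t$. This proves Proposition \ref{comp}.

\section{Proof of the Existence Theorem}

We first approximate the data. Choose smooth densities $\rho_{0,n}\to\rho_0$ in $L^\gamma$, of the form required in Section 4. Choose $\ww_n\in C^\infty_c(\Om)$ converging in $L^2$ to $\mm_0/\sqrt{\rho_0}$, this quotient being zero where $\rho_0=0$. Then the data $\rho_{0,n}$ and $\mm_{0,n}=\sqrt{\rho_{0,n}}\,\ww_n$ are smooth and converge to $(\rho_0,\mm_0)$ in $L^1$. Their energies converge to $E_0$.

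\emph{The case $r\ge d$.} Take $R=\max\{5,r,\gamma+1,2\gamma'+1\}$. Then \eqref{exp} holds for large $s$, and it also holds with $r$ replaced by $R$. Choose positive $\delta_n\to0$ and $\alpha_n\to0$ such that $\alpha_n\int_\Om\rho_{0,n}^{R-1}\to0$. For each $n$, Proposition \ref{gal} and Case A of Proposition \ref{comp} give a finite energy weak solution with the law $\cS_{\delta_n}$, the pressure $a\rho^\gamma+\alpha_n\rho^{R-1}$, and the data $(\rho_{0,n},\mm_{0,n})$. Case B, applied to this sequence, gives the required solution.

\emph{The case $r<d$.} Take
$$R=2\gamma'+1,\qquad s=\frac{dr}{d-r}.$$
Condition \eqref{range} says precisely that $s>(R-1)r'$, and it implies $r>\frac32$. So \eqref{exp} holds. The law $\cS_{1/n}$ has the exponent $R>d$. By the case already proved, there is a finite energy weak solution for this law, with the pressure $a\rho^\gamma$ and the data $(\rho_0,\mm_0)$. Case B of Proposition \ref{comp}, with $\delta_n=1/n$ and $\alpha_n=0$, now gives a solution for $\cS$.

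In both cases the last assertion of Theorem \ref{main} is contained in Proposition \ref{comp}. The proof is complete. \qed

\end{document}
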